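\documentclass[a4paper,11pt,twoside]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}

\newcommand{\tor}{\operatorname{tor}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pl}{\operatorname{pl}}
\newcommand{\Id}{\operatorname{Id}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Reidemeister torsion and presentation length for hyperbolic three-manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every large enough odd $n$, we prove that the logarithm of the $n$-dimensional
Reidemeister torsion of a hyperbolic three-manifold of finite volume is comparable to the
presentation length of its fundamental group, with constants independent of the manifold.
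Hence a single torsion determines the manifold up to finitely many possibilities, and a single
twisted Alexander polynomial does the same for a hyperbolic knot.
\end{abstract}

\section{Introduction}

Let $M$ be a connected, oriented, complete hyperbolic three-manifold of finite volume.
We write $\rho_n$ for the composition of a lift of the holonomy with the irreducible
representation $\sigma_n:\operatorname{SL}(2,\mathbf C)\to\operatorname{SL}(n,\mathbf C)$, $n\geq 2$.
For odd $n$ it does not depend on the lift. If $M$ is closed, then $\rho_n$ is acyclic by
Raghunathan's theorem (see \cite{MPcohom}), and it has a Reidemeister torsion $\tor(M,\rho_n)$,
defined at least up to sign. We use the convention in which torsions are values of twisted
Alexander polynomials, rather than their inverses.

If $M$ has cusps and $n$ is odd, then $\rho_n$ is not acyclic. A choice $\theta=(\theta_i)$ of one
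slope on each cusp provides bases for the homology, and hence a torsion
$\tor(M,\rho_n;\theta)$ \cite{MPhigher}. Let $L(\theta_i)$ be the length of $\theta_i$ on a
horospherical torus rescaled to have area one. The number
$$
T_n(M)=\frac{|\tor(M,\rho_n;\theta)|}{\prod_i L(\theta_i)}
$$
does not depend on $\theta$. For closed $M$ it is just $|\tor(M,\rho_n)|$.

The \emph{presentation length} $\pl(G)$ of a finitely presented group $G$ is the minimum, over its
finite presentations, of the sum of the lengths of the relators.

\begin{theorem}
\label{thm:main}
There are universal constants $n_0$ and $C$ such that, for every odd $n\geq n_0$ and every $M$ as above,
$$
\frac1C\,\pl(\pi_1(M))\ \leq\ \log T_n(M)\ \leq\ C\,n^2\,\pl(\pi_1(M)).
$$
\end{theorem}

\begin{corollary}
\label{cor:finite}
Let $n\geq n_0$ be odd and let $R>0$. Only finitely many $M$ satisfy $T_n(M)\leq R$, and only
finitely many satisfy $|\tor(M,\rho_n;\theta)|\leq R$ for some $\theta$. In particular, the torsion
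of $\rho_n$ determines $M$ up to finitely many possibilities.
\end{corollary}

Menal-Ferrer and Porti \cite{MPmut} showed that the two-dimensional torsion does not separate a
hyperbolic knot from its mutants, whereas torsions of dimension $4$ and $6$ can do so. One would like
to know how many manifolds can share their torsions. M\"uller \cite{Muller} proved that
$n^{-2}\log T_n(M)\to\vol(M)/4\pi$ for closed $M$, and deduced that the whole sequence of torsions
determines $M$ up to finitely many possibilities. The asymptotic formula was extended to cusped
manifolds in \cite{MPhigher}. In \cite[\S4.2]{PortiSurvey}, Porti considers whether finitely many
torsions are enough. He observes that they are when the volume is bounded, and leaves open the
possibility of a sequence of manifolds, with volume going to infinity, whose torsions agree up to a
given dimension. Corollary~\ref{cor:finite} rules this out once that dimension exceeds a universal
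bound, and it needs only one torsion.

For a hyperbolic knot $K\subset S^3$ and odd $n$, let $\Delta_K^n(t)$ be Wada's twisted Alexander
polynomial for $\rho_n$, divided by $t-1$, as in \cite{BDHP}.

\begin{corollary}
\label{cor:knots}
Let $n\geq n_0$ be odd and let $R>0$. Only finitely many hyperbolic knots satisfy
$|\Delta_K^n(1)|\leq R$. In particular, only finitely many have a given polynomial $\Delta_K^n$.
\end{corollary}

This fails for the Alexander, Jones and HOMFLY polynomials, by Kanenobu's examples \cite{Kanenobu}.

The volume is not a proper function in dimension three, so manifolds cannot be counted by volume as
they are in higher dimensions \cite{BGLM}. They can be counted by torsion, and the count shows that
the finite ambiguity in Corollary~\ref{cor:finite} can be very large.

\begin{theorem}
\label{thm:count}
Let $n\geq n_0$ be odd and let $N\geq 2$. There are $a=a(n,N)>0$ and a universal $b$ such that the
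following hold for all large $R$.
\begin{itemize}
\item[(i)] Up to isometry, at most $R^{\,b\log\log R}$ manifolds satisfy $T_n(M)\leq R$.
\item[(ii)] At least $R^{\,a\log\log R}$ of them are closed, have the same volume and, for suitable
lifts of the holonomy, have the same torsions up to sign in all dimensions $2,\dots,N$.
\end{itemize}
\end{theorem}

We prove Theorem~\ref{thm:main} by comparing both sides with
\begin{equation}
\label{eqn:Theta}
\Theta(M)=\vol(M)+\Lambda(M),\qquad\textrm{where}\quad
\Lambda(M)=\sum_{\ell(\gamma)<\varepsilon}\log\frac1{\ell(\gamma)} .
\end{equation}
The sum runs over the closed geodesics shorter than a universal constant $\varepsilon$.

On the side of torsion, we start from a product formula of Park \cite{Park,ParkCusps}, which refines
M\"uller's theorem. Park also used the modularity of the Dedekind eta function to pass to the limit
in Dehn fillings. Here modularity is combined with the volume of Margulis tubes to get an estimate
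that is uniform in $M$. Comparisons of torsion and volume in a fixed dimension $n$ were known along
sequences of manifolds that converge locally to $\mathbf H^3$ \cite{BV,ABBGNRS}.

On the side of groups, Cooper \cite{Cooper} bounded the volume by the presentation length. White
\cite{White} and Agol and Liu \cite{AgolLiu} bounded the diameter, and hence each single term of
$\Lambda(M)$. We adapt their method so that it controls all tubes at once. In the opposite direction,
Gelander \cite{Gelander} and Delzant and Potyagailo \cite{DP} bounded in terms of the volume the part
of a presentation that does not involve the tubes. The upper bound of Theorem~\ref{thm:main} is a
twisted analogue of the bound for the torsion subgroup of $H_1(G;\mathbf Z)$ in terms of a
presentation of $G$ \cite{PP}, which has no converse.

The constant $n_0$ is effective but very large, and we prove nothing for the adjoint torsion, $n=3$.
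The assumption that $n$ is odd cannot be removed.

Section~\ref{sec:thin} contains the facts about the thin part that we need.
We compare $\Theta(M)$ with the torsion in Section~\ref{sec:torsion} and with the presentation length
in Section~\ref{sec:presentation}. The results above are deduced in Section~\ref{sec:counting}.
Section~\ref{sec:example} explains the role of parity on an example, and Section~\ref{sec:other}
gives one more application and some questions.

\section{The thin part}
\label{sec:thin}

Write $M=\mathbf H^3/\Gamma$. Closed geodesics are always primitive and unoriented. The complex length
of $\gamma$ is $\lambda(\gamma)$, and $\ell(\gamma)$ is its real part. The letter $C$ denotes a
universal positive constant, which may change from line to line.

\subsection{Tubes and cusps}

Fix a Margulis constant $\mu\in(0,1)$: two elements of $\Gamma$ that move a point by less than $\mu$
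commute. Define $\varepsilon$ by
$$
\sqrt{8\varepsilon}=\frac{\mu}{2\sinh 3}.
$$
A closed geodesic is \emph{short} if its length is less than $\varepsilon$, and \emph{long} otherwise.

For a lattice $\mathcal L\subset\mathbf C$, let $w(\mathcal L)$ be the length of a shortest nonzero
vector, and put
$$
h(\mathcal L)=\operatorname{area}(\mathbf C/\mathcal L)/w(\mathcal L)^2 .
$$
This depends only on the similarity class of $\mathcal L$, and $h(\mathcal L)\geq\sqrt3/2$.

To a short geodesic $\gamma$, of length $\ell$, we attach the lattice
$\mathbf Z\lambda(\gamma)+2\pi i\mathbf Z$, of covolume $2\pi\ell$. It satisfies
$w^2\leq 4\pi\ell/\sqrt3<8\ell$. A shortest vector is therefore not in $2\pi i\mathbf Z$, and so
\begin{equation}
\label{eqn:w}
\ell\leq w<\sqrt{8\ell}.
\end{equation}
Define $r_\gamma$ by $w\sinh r_\gamma=\mu/2$. Then $r_\gamma>3$. Let $U_\gamma$ be the closed
neighborhood of $\gamma$ of radius $r_\gamma$.

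To a cusp we attach its lattice of translations, and the closed horoball neighborhood on whose
boundary the shortest translation has Euclidean length $\mu/2$.

We call these tubes and cusp neighborhoods the \emph{thin pieces} of $M$. For a thin piece $U$,
we write $h(U)$ for the invariant $h$ of its lattice.

Recall that an isometry of complex length $v$ moves a point at distance $r$ from its axis by the
distance $d$ given by
\begin{equation}
\label{eqn:displacement}
\sinh^2(d/2)=\sinh^2(\operatorname{Re}v/2)+|\sinh(v/2)|^2\sinh^2 r .
\end{equation}

\begin{lemma}
\label{lem:pieces}
The thin pieces are embedded and pairwise disjoint, and $\vol(U)=\mu^2h(U)/8$. Hence
$\sum_U h(U)\leq C\vol(M)$, and there are at most $C\vol(M)$ thin pieces.
\end{lemma}

\begin{proof}
A shortest vector in the lattice of $\gamma$ is the complex length of a nontrivial power of $\gamma$.
By (\ref{eqn:displacement}), this power moves each point within distance $r_\gamma$ of the axis by a
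distance $d$ with
$$
\sinh(d/2)\leq\sinh(w/2)\cosh r_\gamma\leq\tfrac34\, w\cosh r_\gamma<\mu/2 .
$$
So $d<\mu$. Likewise, each point of one of the chosen horoballs is moved by less than $\mu$ by a
parabolic element that preserves it. If two of these subsets of $\mathbf H^3$ meet, then the
corresponding elements commute, so they have the same fixed points and the two subsets coincide.

The volume of $U_\gamma$ is $\pi\ell\sinh^2r_\gamma=\pi\ell\mu^2/(4w^2)=\mu^2h/8$. The volume of a
cusp neighborhood is half the area of its boundary, which again gives $\mu^2h/8$.
\end{proof}

Let $U'\subset U$ be obtained by pushing $\partial U$ inwards a distance $1$. Let $X$ be the
complement in $M$ of the interiors of all the $U'$. It is compact and connected. Since $r_\gamma>3$,
\begin{equation}
\label{eqn:shrunk}
\sinh(r_\gamma-1)\geq\tfrac13\sinh r_\gamma=\frac{\mu}{6w}.
\end{equation}

\begin{lemma}
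\label{lem:thick}
There is a universal $\delta\in(0,\varepsilon]$ such that every nontrivial element of $\Gamma$ moves
every point in the preimage of $X$ by at least $\delta$.
\end{lemma}

\begin{proof}
Suppose that $g\neq1$ moves such a point by $d<\varepsilon$. If $g$ is loxodromic, then it is a power
of a short geodesic $\gamma$. Its complex length $v$, chosen with $|\Im v|\leq\pi$, is a nonzero
vector of the lattice of $\gamma$, so $|\sinh(v/2)|\geq|v|/\pi\geq w/\pi$. By
(\ref{eqn:displacement}) and (\ref{eqn:shrunk}), $\sinh(d/2)\geq\mu/(6\pi)$. If $g$ is parabolic, then
$2\sinh(d/2)$ is its Euclidean translation length on the horosphere through the point, which is at
least $\mu/(2e)$.
\end{proof}

\subsection{Long geodesics}

\begin{lemma}
\label{lem:long}
We have $\sum_{\gamma\ \mathrm{long}}e^{-3\ell(\gamma)}\leq C\vol(M)$.
\end{lemma}

\begin{proof}
It is enough to show that at most $Ce^{2x}\vol(M)$ long geodesics have length at most $x$. Choose a
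maximal $\delta$-separated subset of $X$, for the distance of $M$. By Lemma~\ref{lem:thick} it has at
most $C\vol(M)$ points. The only closed geodesics contained in thin pieces are the cores of the tubes,
so every long geodesic meets $X$. If its length is at most $x$, it is freely homotopic to a loop of
length at most $x+2\delta$ based at one of the chosen points. Balls of radius $\delta/2$ about the
lifts of such a point are disjoint. Comparing volumes in $\mathbf H^3$, at most $Ce^{2x}$ elements of
$\Gamma$ move a given lift by at most $x+2\delta$.
\end{proof}

\section{Torsion and geometry}
\label{sec:torsion}

\subsection{Park's formula}

Let $\eta(z)=e^{\pi iz/12}\prod_{m\geq1}(1-e^{2\pi imz})$ be the Dedekind eta function. For each cusp,
choose $z_i$ in the upper half-plane so that its lattice is similar to $\mathbf Z+z_i\mathbf Z$, with
$\theta_i$ corresponding to $1$. Thus $L(\theta_i)=(\Im z_i)^{-1/2}$.

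\begin{theorem}[\cite{Park} for closed $M$, {\cite[Theorem~1.1]{ParkCusps}} for cusped $M$]
\label{thm:park}
For $n=2k+1\geq5$,
$$
|\tor(M,\rho_n;\theta)|=
\exp\Big(\frac{3n^2-1}{12\pi}\vol(M)\Big)\;\prod_i|\eta(z_i)|^2\;
\prod_\gamma\prod_{m>k}\big|1-e^{-m\lambda(\gamma)}\big|^2 ,
$$
where $\gamma$ runs over the closed geodesics of $M$.
\end{theorem}

Park uses the reciprocal convention for torsion, and his product runs over oriented geodesics, which
accounts for the last square.

\subsection{A uniform estimate}

By modularity of $\eta$, the number $I(\mathcal L)=(\Im z)^{1/2}|\eta(z)|^2$ depends only on the
similarity class of $\mathcal L=\mathbf Z+z\mathbf Z$. Taking $z$ in the standard fundamental domain,
we have $\Im z=h(\mathcal L)\geq\sqrt3/2$, and therefore
\begin{equation}
\label{eqn:I}
|\log I(\mathcal L)|\leq C\,h(\mathcal L).
\end{equation}
The factor of a cusp in Theorem~\ref{thm:park} is $|\eta(z_i)|^2=L(\theta_i)\,I(\mathbf Z+z_i\mathbf Z)$.
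This shows that $T_n(M)$ is independent of $\theta$ for $n\geq5$. The factor of a short geodesic has
a similar form.

\begin{lemma}
\label{lem:short}
Let $\gamma$ be a short geodesic of length $\ell$, let $q=e^{-\lambda(\gamma)}$, and let $n=2k+1\geq 5$. Then
$$
\frac12\log\frac1\ell-Cn\,h(U_\gamma)\ \leq\ \log\prod_{m>k}|1-q^m|^2\ \leq\ n\log\frac1\ell+Cn\,h(U_\gamma).
$$
\end{lemma}

\begin{proof}
Put $z=i\lambda(\gamma)/2\pi$. Then $q=e^{2\pi iz}$, $\Im z=\ell/2\pi$, and
$\mathcal L=\mathbf Z+z\mathbf Z$ is similar to the lattice of $\gamma$. Hence
$$
\prod_{m>k}|1-q^m|^2=e^{\ell/12}\Big(\frac{2\pi}\ell\Big)^{1/2}I(\mathcal L)\prod_{m=1}^k|1-q^m|^{-2}.
$$
Now use (\ref{eqn:I}), the inequalities $\ell/2\leq1-e^{-\ell}\leq|1-q^m|\leq2$, and
$h(U_\gamma)\geq\sqrt3/2$.
\end{proof}

\begin{proposition}
\label{prop:torsion}
For every odd $n\geq5$,
$$
\Big(\frac{n^2}{4\pi}-Cn\Big)\vol(M)+\frac12\Lambda(M)\ \leq\ \log T_n(M)\ \leq\
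\Big(\frac{n^2}{4\pi}+Cn\Big)\vol(M)+n\Lambda(M).
$$
\end{proposition}

\begin{proof}
Take logarithms in Theorem~\ref{thm:park}. By (\ref{eqn:I}), each cusp $U$ contributes at most
$Ch(U)$ in absolute value to $\log T_n(M)$. The short geodesics are estimated by
Lemma~\ref{lem:short}. By Lemma~\ref{lem:pieces}, the error terms from all thin pieces add up to at
most $Cn\vol(M)$. For a long geodesic, as $k\geq2$,
$$
\sum_{m>k}\Big|\log\big|1-e^{-m\lambda(\gamma)}\big|\Big|
\leq-\sum_{m\geq3}\log\big(1-e^{-m\ell(\gamma)}\big)\leq Ce^{-3\ell(\gamma)} .
$$
By Lemma~\ref{lem:long}, the long geodesics contribute at most $C\vol(M)$ in absolute value.
\end{proof}

\begin{corollary}
\label{cor:torsion}
There is a universal $n_0\geq5$ such that, for every odd $n\geq n_0$ and every $\theta$,
$$
\tfrac12\Theta(M)\leq\log T_n(M)\leq Cn^2\,\Theta(M)
\qquad\textrm{and}\qquad
\tfrac12\Theta(M)\leq\log|\tor(M,\rho_n;\theta)| .
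$$
\end{corollary}

\begin{proof}
A slope on a cusp $U$ has $L(\theta_i)\geq h(U)^{-1/2}$, so $\sum_i\log L(\theta_i)\geq-C\vol(M)$ by
Lemma~\ref{lem:pieces}. Apply Proposition~\ref{prop:torsion}, with $n_0$ so large that
$n^2/4\pi-Cn-C\geq1/2$ for all $n\geq n_0$.
\end{proof}

\section{Presentations and geometry}
\label{sec:presentation}

This section does not involve torsion. In Subsection~\ref{subsec:upper} we construct a presentation
of $\Gamma$ of length at most $C\Theta(M)$. In the other two subsections we show that every
presentation has length at least $\Theta(M)/C$.

\subsection{A short presentation}
\label{subsec:upper}

\begin{proposition}
\label{prop:upper}
We have $\pl(\Gamma)\leq C\,\Theta(M)$.
\end{proposition}

\begin{proof}
Give $X$ its path metric. A loop in $X$ of length less than $\delta$ lies in an embedded ball of $M$
that misses the short geodesics. The complement of the short geodesics retracts to $X$, so the loop is
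null-homotopic in $X$.

Let $r=\delta/10$, and let $P$ be a maximal $r$-separated subset of $X$. Every ball of $X$ of radius
$r/2$ contains a hyperbolic ball of radius $r/4$: if its center is near $\partial X$, move it a
distance $r/4$ along the inward normal of $X$. Hence $P$ has at most $C\vol(M)$ points, and each of
them is within $3r$ of at most $C$ others. Let $Y$ be the two-complex with vertex set $P$, an edge for
each pair at distance at most $3r$, and a triangle for each triple of pairwise adjacent vertices.
Sending edges to shortest paths defines a map $Y\to X$, because $9r<\delta$. This map is an
isomorphism on fundamental groups, and a loop of length $x$ in $X$ is represented by an edge loop with
at most $x/r+1$ edges. Both facts are standard (cf.\ \cite[Chapter~5]{Gromov}): one cuts loops and
homotopies into pieces of diameter at most $r$, and moves the vertices to $P$. So $\pi_1(X)$ has a
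presentation of length at most $C\vol(M)$, whose generators are the edges of $Y$.

To obtain $\Gamma$ we must kill the meridian of each tube. Let $\gamma$ be short, of length $\ell$.
The flat torus $\partial U_\gamma'$ has area
$$
A=2\pi\ell\sinh(r_\gamma-1)\cosh(r_\gamma-1)\leq3\vol(U_\gamma).
$$
Its meridian has length $2\pi\sinh(r_\gamma-1)$, which lies between $1$ and $C/\ell$ by (\ref{eqn:w}).
Every essential loop on this torus is either a multiple of the meridian or essential in $M$, so it has
length at least $\delta$. Let $u_1,u_2$ be a reduced basis of the fundamental group of the torus.
The angle between them is in $[\pi/3,2\pi/3]$. It follows that $u_1$ and $u_2$ have length at most
$CA$, and that the meridian is $u_1^{b_1}u_2^{b_2}$ with $|b_1|,|b_2|\leq C/\ell$.

For $j=1,2$, add generators $x_{j,0},x_{j,1},\dots$, at most $C\log(1/\ell)$ of them, with relations
$x_{j,0}=u_j$ and $x_{j,i+1}=x_{j,i}^2$. Here $u_j$ is written as a word of length at most $CA$.
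Using the binary expansions of $b_1$ and $b_2$, the meridian becomes a word of length at most
$C\log(1/\ell)$, which we add as a relator. The length of the presentation has grown by at most
$C(\vol(U_\gamma)+\log(1/\ell))$. The proposition follows by summing over $\gamma$.
\end{proof}

\subsection{Straight two-complexes}

Call a homomorphism $\varphi:G\to\Gamma$ \emph{essential} if
$\varphi^*:H^2(\Gamma;\mathcal A)\to H^2(G;\mathcal A)$ is injective for every
$\mathbf Q[\Gamma]$-module $\mathcal A$. The identity of $\Gamma$ is essential.

\begin{proposition}
\label{prop:lower}
If $G$ is finitely presented and there is an essential homomorphism $\varphi:G\to\Gamma$, then
$\Theta(M)\leq C\pl(G)$.
\end{proposition}

The proof takes the rest of this section. By subdividing a presentation complex, we get a finite
simplicial two-complex $Z$ with $\pi_1(Z)=G$ and with $t\leq C\pl(G)$ triangles. Let $f:Z\to M$
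induce $\varphi$. After a homotopy, $f$ sends the vertices to points in general position outside the
thin pieces, and each simplex lifts to a nondegenerate geodesic simplex in $\mathbf H^3$. With the
induced metric, $Z$ has area at most $\pi t$.

A classifying space for $G$ is obtained from $Z$ by adding cells of dimension at least three. Hence
\begin{equation}
\label{eqn:inj}
f^*:H^2(M;\mathcal A)\to H^2(Z;\mathcal A)\quad\textrm{is injective for every }\mathcal A .
\end{equation}

\begin{lemma}
\label{lem:thom}
Let $V\subset M$ be an embedded solid torus whose core represents a loxodromic element $g$. Assume
that $f$ is transverse to $\partial V$ on every simplex. Then
$$
f_*:H_2(f^{-1}(V),f^{-1}(\partial V);\mathbf Q)\to H_2(V,\partial V;\mathbf Q)
$$
is nonzero. In particular, $f(Z)$ meets $V$.
\end{lemma}

\begin{proof}
Let $\mathcal A=\mathbf Q[\Gamma/\langle g\rangle]$. Over $V$, the coset $\langle g\rangle$ is a flat
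section of $\mathcal A$, so it gives a map of local systems $j:\mathbf Q\to\mathcal A|_V$. Let
$u\in H^2(V,\partial V;\mathbf Q)$ be the Thom class of the core, and let
$\alpha\in H^2(M;\mathcal A)$ be the extension by zero of $j_*u$.

Let $\overline M$ be a compact core of $M$ containing $V$, and let $\overline M_g$ be its covering
with group $\langle g\rangle$. The Poincar\'e dual of $\alpha$ lies in
$$
H_1(\overline M,\partial\overline M;\mathcal A)=H_1(\overline M_g,\partial\overline M_g;\mathbf Q),
$$
and it is the class of the closed lift of the core. This lift generates
$H_1(\overline M_g;\mathbf Q)\cong\mathbf Q$. The components of $\partial\overline M_g$ are planes,
because no nontrivial power of $g$ is parabolic. Hence the lift is also nonzero in relative homology,
and $\alpha\neq0$.

By (\ref{eqn:inj}), $f^*\alpha\neq0$. As $f^*\alpha$ is the extension by zero of $j_*f^*u$, the class
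$f^*u\in H^2(f^{-1}(V),f^{-1}(\partial V);\mathbf Q)$ is nonzero. This is dual to the assertion.
\end{proof}

The next lemma is Cooper's inequality \cite{Cooper}, see \cite{AgolLiu} for cusps. We repeat the
argument in our setting.

\begin{lemma}
\label{lem:cooper}
We have $\vol(M)\leq\pi t$.
\end{lemma}

\begin{proof}
Let $W$ be a component of $M\setminus f(Z)$. By Lemma~\ref{lem:thom}, the image of $\pi_1(W)$ in
$\Gamma$ contains no loxodromic element. So it fixes a point at infinity. The unit vector field
pointing away from this point descends to $W$, and it has divergence $2$. The set $f(Z)$ is a finite
union of geodesic simplices, and the area of the cross-sections of the cusps tends to zero. By the
divergence theorem, $2\vol(W)$ is at most the area of the frontier of $W$, where a face is counted once
for each of its sides that lies in $W$. Summing over $W$ gives $2\vol(M)\leq2\pi t$.
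\end{proof}

\subsection{Bounding all tubes at once}

Lemma~\ref{lem:thom} provides a relative two-cycle in each tube, and we need to bound its
coefficients. A bound that is exponential in the number of cells is not enough, because one triangle
may cross many tubes.

\begin{lemma}
\label{lem:matrix}
Let $D$ be a matrix with entries in $\{0,\pm1\}$. Suppose that every column has at most three nonzero
entries, and that at most $s$ columns have three. Then $\ker D$ is spanned over $\mathbf Q$ by
integer vectors whose entries have absolute value at most $4\cdot192^s$.
\end{lemma}

\begin{proof}
The kernel is spanned by its nonzero vectors of minimal support. Let $z$ be one of them, with support
$S$. We may assume that $|S|>1$. The matrix $D_S$ formed by the columns in $S$ has rank $|S|-1$. By
Cramer's rule, $z$ is proportional to a vector whose entries are minors of $D_S$, up to sign. So it
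suffices to bound these minors.

Let $H$ be the graph whose vertices are the nonzero rows of $D_S$, with one edge for each column that
has exactly two nonzero entries. Suppose that some component of $H$ meets no column with three nonzero
entries. Then the restriction of $z$ to the columns supported in this component is again in the
kernel, so $H$ is connected, by minimality. Thus $H$ always has at most $3s+1$ components. The rank of
any set of columns of $D_S$ is at least its cardinality minus one. So in each component the number of
edges exceeds the number of vertices by at most one. It follows that any family of disjoint cycles in
$H$ has at most $6s+2$ members.

Expand a minor of $D_S$ along the columns that have three nonzero entries. We get a signed sum of at
most $3^s$ minors, whose columns have at most two nonzero entries. In each of these, expand along a
row or a column with at most one nonzero entry, for as long as possible. If the minor is nonzero, what
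remains splits into blocks that correspond to disjoint cycles of $H$, and each block has determinant
$\pm2$. This gives the bound $3^s\,2^{6s+2}=4\cdot192^s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $\gamma$ be a short geodesic of length $\ell$, and let $a_\gamma$ be the area of
$f^{-1}(U_\gamma)$. By the coarea formula and Sard's theorem, there is $r\in(r_\gamma-1,r_\gamma)$
such that the tube $V$ of radius $r$ about $\gamma$ has the following properties: $f$ is transverse
to $\partial V$, and $f^{-1}(\partial V)$ has length at most $a_\gamma$.

The lifts of $V$ to $\mathbf H^3$ are convex and contain no lift of a vertex. So $f^{-1}(V)$ meets
each edge of $Z$ in segments and each triangle in convex discs. These are the cells of a relative
cell structure on $(f^{-1}(V),f^{-1}(\partial V))$, with no cells of dimension zero. A disc meets each
side of its triangle in at most one segment. Hence the boundary matrix $D$ is as in
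Lemma~\ref{lem:matrix}, with $s=s_\gamma$ equal to the number of discs that meet all three sides.

By Lemmas~\ref{lem:thom} and~\ref{lem:matrix}, there is an integral relative two-cycle $z$, with
coefficients bounded by $4\cdot192^{s_\gamma}$, whose image in $H_2(V,\partial V)$ is nonzero. Then
$f(\partial z)$ is a one-cycle of total length at most $4\cdot192^{s_\gamma}a_\gamma$, and it
represents a nonzero multiple of the meridian of the flat torus $\partial V$. Therefore, using
(\ref{eqn:w}) and (\ref{eqn:shrunk}),
$$
4\cdot192^{s_\gamma}a_\gamma\ \geq\ 2\pi\sinh r\ \geq\ \frac{\pi\mu}{3\sqrt{8\ell}} .
$$
Taking logarithms,
\begin{equation}
\label{eqn:onetube}
\log\frac1{\ell(\gamma)}\leq C\,(1+s_\gamma+a_\gamma).
\end{equation}

We now sum over $\gamma$. Two disjoint compact convex subsets of a triangle are strictly separated by
a line, and a line cannot cross the interiors of all three sides. So each triangle contains at most
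one disc that meets its three sides, even when all tubes are taken together. Thus
$\sum s_\gamma\leq t$. Since the tubes are disjoint, $\sum a_\gamma\leq\pi t$. By
Lemmas~\ref{lem:pieces} and~\ref{lem:cooper}, there are at most $Ct$ short geodesics. So
(\ref{eqn:onetube}) gives $\Lambda(M)\leq Ct$, and Lemma~\ref{lem:cooper} completes the proof.
\end{proof}

\section{Finiteness and counting}
\label{sec:counting}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:upper} and~\ref{prop:lower},
$\pl(\Gamma)/C\leq\Theta(M)\leq C\pl(\Gamma)$. Now apply Corollary~\ref{cor:torsion}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite} and Theorem~\ref{thm:count}(i)]
Suppose that $T_n(M)\leq R$ or that $|\tor(M,\rho_n;\theta)|\leq R$. By Corollary~\ref{cor:torsion}
and Proposition~\ref{prop:upper}, $\Gamma$ has a presentation of length at most an integer
$m\leq C\log R$. Every generator occurs in a relator, because $\Gamma$ has no infinite cyclic free
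factor. Up to renaming the generators, there are at most $(m+1)(4m)^m$ such presentations. By
Mostow--Prasad rigidity, each of them accounts for at most one isometry class.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:knots}]
Let $M=S^3\setminus K$ and let $\theta$ be the longitude. Then
$|\Delta_K^n(1)|=|\tor(M,\rho_n;\theta)|$, see \cite{Goda} and \cite[\S2]{BDHP}. By
Corollary~\ref{cor:finite} there are finitely many possible complements. By \cite{GordonLuecke}
there are finitely many possible knots.
\end{proof}

The lower bound in Theorem~\ref{thm:count} comes from a pigeonhole argument. Coverings are counted as
in \cite{BGLM}, and there are far more of them than there are possible values of the torsion.

\begin{proof}[Proof of Theorem~\ref{thm:count}(ii)]
Fix a closed non-arithmetic manifold $M_0=\mathbf H^3/\Gamma_0$ whose group maps onto the free group of
rank two. Such a manifold exists, for instance by \cite{Agol}. The free group has at least $d!$
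subgroups of index $d$, hence so does $\Gamma_0$. An isometry between two of the corresponding
coverings comes from the commensurator of $\Gamma_0$. By Margulis' theorem \cite{Margulis}, this
commensurator contains $\Gamma_0$ with a finite index $\nu$. So we obtain at least $d!/(\nu d)$
pairwise non-isometric coverings of degree $d$.

Fix a triangulation of $M_0$ and a lift of its holonomy with entries in a number field $F$, and pull
them back to the coverings. In what follows, $B$ denotes constants that depend only on these choices
and on $N$. For a covering $M$ of degree $d$ and $2\leq j\leq N$, the complex $C_*(M;\rho_j)$ is
acyclic and has dimension at most $Bd$. Its boundary matrices have at most $B$ nonzero entries in each
column. All these entries lie in a finite subset of $F$ that is independent of $M$ and $d$.

Up to sign, the torsion is an alternating product of three minors of these matrices
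\cite[\S2]{Turaev}. After multiplying by a fixed common denominator raised to the power $Bd$, each
minor is an algebraic integer of $F$ whose conjugates all have modulus at most $e^{Bd}$. There are at
most $e^{Bd}$ such integers, after increasing $B$. So the tuple $(\pm\tor(M,\rho_j))_{2\leq j\leq N}$
takes at most $e^{Bd}$ values, and some value is taken by at least $d!\,e^{-Bd}$ of our coverings.

These coverings all have volume $d\vol(M_0)$. Lifting a presentation complex of $\Gamma_0$ gives
$\pl(\pi_1(M))\leq Bd$, so $\log T_n(M)\leq Bn^2d$ by Theorem~\ref{thm:main}. It remains to take
$d=\lfloor\log R/(Bn^2)\rfloor$.
\end{proof}

\section{Example: surgeries on the figure-eight knot}
\label{sec:example}

Let $E$ be the exterior of the figure-eight knot, and let $M_q$ be the result of $1/q$ surgery, with
$q$ large. The volumes of the $M_q$ are bounded. The core of the filling is freely homotopic to the
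longitude $l$, and its length is comparable to $q^{-2}$. The lengths of the other closed geodesics are
bounded below. Hence $\Theta(M_q)=2\log q+O(1)$. So $\pl(\pi_1(M_q))$ is comparable to $\log q$, and
for a fixed odd $n\geq5$, Proposition~\ref{prop:torsion} shows that $T_n(M_q)$ is at least a positive
multiple of $q$.

The behavior for even $n$ is different, as is known from the surgery formulas of
\cite{MPhigher,PortiSurvey}. Let $\rho^q$ be the unique lift of the holonomy of $M_q$. Along even
values of $q$, its restriction to $\pi_1(E)$ converges, after conjugation, to a lift $\rho$ of the
complete holonomy. The representation $\sigma_n\circ\rho$ is acyclic, and
$\operatorname{trace}(\rho(l))=-2$ \cite{MPcohom,MPhigher}. By Mayer--Vietoris,
$$
\tor(M_q,\sigma_n\circ\rho^q)=
\frac{\tor(E,\sigma_n\circ\rho^q)}{\det(\Id-\sigma_n(\rho^q(l)))}
\ \longrightarrow\ \frac{\tor(E,\sigma_n\circ\rho)}{2^n}.
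$$
So infinitely many manifolds have bounded torsion. Thus, for $n\geq n_0$, the modulus of the
$n$-dimensional torsion is a proper function on closed hyperbolic three-manifolds if and only if $n$
is odd. The difference comes from the factor $(2\pi/\ell)^{1/2}$ in the proof of
Lemma~\ref{lem:short}, which reflects the modular weight of $\eta$.

\section{Other maps and other dimensions}
\label{sec:other}

Proposition~\ref{prop:lower} was stated for essential homomorphisms because it then shows that torsion
is coarsely monotone under maps of nonzero degree.

\begin{corollary}
Let $g:M'\to M$ be a map of nonzero degree between closed oriented three-manifolds, with $M$
hyperbolic, and let $n\geq n_0$ be odd. Then $\log T_n(M)\leq Cn^2\pl(\pi_1(M'))$. If $M'$ is also
hyperbolic, then $\log T_n(M)\leq Cn^2\log T_n(M')$.
\end{corollary}

\begin{proof}
For $\alpha\in H^2(M;\mathcal A)$ we have $g_*(g^*\alpha\cap[M'])=\deg(g)\,\alpha\cap[M]$. So $g^*$ is
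injective, by Poincar\'e duality. It factors through $H^2(\pi_1(M');\mathcal A)$, hence $g$ induces an
essential homomorphism. Apply Proposition~\ref{prop:lower}, Corollary~\ref{cor:torsion} and
Theorem~\ref{thm:main}.
\end{proof}

We used that $n$ is large only to make the main term $n^2\vol(M)/4\pi$ larger than an error term of
size $Cn\vol(M)$. The constant $C$ comes from the Margulis lemma, and our estimates are far too rough
for small $n$. For $n=3$ there is a further difficulty, since the product over geodesics no longer
converges absolutely. This case is of special interest, because the adjoint torsion is invariant under
mutation (see \cite[\S6]{MPmut}).

\begin{question}
Does Theorem~\ref{thm:main} hold for every odd $n\geq3$, up to an additive constant?
\end{question}

In even dimensions the torsion is not proper, but the example of Section~\ref{sec:example} does not
show that it takes any value infinitely often.

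\begin{question}
For even $n$, and in particular for $n=2$, can infinitely many hyperbolic three-manifolds have the
same torsion?
\end{question}

\begin{footnotesize}
\begin{thebibliography}{99}

\bibitem{ABBGNRS} M.~Abert, N.~Bergeron, I.~Biringer, T.~Gelander, N.~Nikolov, J.~Raimbault and
I.~Samet. On the growth of $L^2$-invariants for sequences of lattices in Lie groups.
\emph{Ann. of Math.} 185 (2017).

\bibitem{Agol} I.~Agol. The virtual Haken conjecture. \emph{Doc. Math.} 18 (2013).

\bibitem{AgolLiu} I.~Agol and Y.~Liu. Presentation length and Simon's conjecture.
\emph{J. Amer. Math. Soc.} 25 (2012), 151--187.

\bibitem{BDHP} L.~B\'enard, J.~Dubois, M.~Heusener and J.~Porti. Asymptotics of twisted Alexander
polynomials and hyperbolic volume. arXiv:1912.12946.

\bibitem{BV} N.~Bergeron and A.~Venkatesh. The asymptotic growth of torsion homology for arithmetic
groups. \emph{J. Inst. Math. Jussieu} 12 (2013).

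\bibitem{BGLM} M.~Burger, T.~Gelander, A.~Lubotzky and S.~Mozes. Counting hyperbolic manifolds.
\emph{Geom. Funct. Anal.} 12 (2002).

\bibitem{Cooper} D.~Cooper. The volume of a closed hyperbolic 3-manifold is bounded by $\pi$ times the
length of any presentation of its fundamental group. \emph{Proc. Amer. Math. Soc.} 127 (1999), 941--942.

\bibitem{DP} T.~Delzant and L.~Potyagailo. On the complexity and volume of hyperbolic 3-manifolds.
arXiv:0811.4274.

\bibitem{Gelander} T.~Gelander. Homotopy type and volume of locally symmetric manifolds.
\emph{Duke Math. J.} 124 (2004).

\bibitem{Goda} H.~Goda. Twisted Alexander invariants and hyperbolic volume.
\emph{Proc. Japan Acad. Ser. A} 93 (2017).

\bibitem{GordonLuecke} C.~McA.~Gordon and J.~Luecke. Knots are determined by their complements.
\emph{J. Amer. Math. Soc.} 2 (1989).

\bibitem{Gromov} M.~Gromov. \emph{Metric structures for Riemannian and non-Riemannian spaces}.
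Birkh\"auser, 1999.

\bibitem{Kanenobu} T.~Kanenobu. Infinitely many knots with the same polynomial invariant.
\emph{Proc. Amer. Math. Soc.} 97 (1986).

\bibitem{Margulis} G.~A.~Margulis. \emph{Discrete subgroups of semisimple Lie groups}. Springer, 1991.

\bibitem{MPcohom} P.~Menal-Ferrer and J.~Porti. Twisted cohomology for hyperbolic three manifolds.
\emph{Osaka J. Math.} 49 (2012).

\bibitem{MPmut} P.~Menal-Ferrer and J.~Porti. Mutation and $\operatorname{SL}(2,\mathbf C)$-Reidemeister
torsion for hyperbolic knots. arXiv preprint, August 2011.

\bibitem{MPhigher} P.~Menal-Ferrer and J.~Porti. Higher-dimensional Reidemeister torsion invariants for
cusped hyperbolic 3-manifolds. \emph{J. Topol.} 7 (2014). arXiv:1110.3718.

\bibitem{Muller} W.~M\"uller. The asymptotics of the Ray--Singer analytic torsion of hyperbolic
3-manifolds. arXiv:1003.5168.

\bibitem{Park} J.~Park. Reidemeister torsion, complex volume and the Zograf infinite product for
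hyperbolic 3-manifolds. \emph{Geom. Topol.} 23 (2019). arXiv:1612.06480.

\bibitem{ParkCusps} J.~Park. Reidemeister torsion, complex volume, and Zograf infinite product for
hyperbolic 3-manifolds with cusps. arXiv:1712.08270.

\bibitem{PP} E.~Pervova and C.~Petronio. Complexity and $T$-invariant of Abelian and Milnor groups, and
complexity of 3-manifolds. arXiv:math/0412187.

\bibitem{PortiSurvey} J.~Porti. Reidemeister torsion, hyperbolic three-manifolds, and character
varieties. arXiv:1511.00400.

\bibitem{Turaev} V.~Turaev. \emph{Introduction to combinatorial torsions}. Birkh\"auser, 2001.

\bibitem{White} M.~E.~White. A diameter bound for closed, hyperbolic 3-manifolds. arXiv:math/0104192.

\end{thebibliography}
\end{footnotesize}

\end{document}
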